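\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}

\title{On the rigidity of almost holomorphic surfaces and maps in K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove \L ojasiewicz inequalities for the area and for the Dirichlet energy near the holomorphic curves of an arbitrary compact K\"ahler manifold. Under bounds on area and topology, they hold uniformly near singular, reducible and multiply covered curves, and across all holomorphic bubble trees. The metric is only assumed smooth, and there is no hypothesis on curvature or on obstructions. Consequently, almost holomorphic minimal surfaces are holomorphic, and global almost holomorphic solutions of the mean curvature flow and the harmonic map flow have unique limits. For the latter flow, the map left at a finite singular time is continuous.
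\end{abstract}

\section{Introduction}

Holomorphic curves in a compact K\"ahler manifold $(N,J,g,\omega)$ minimize both area and energy in their homology class. The reason is the following identity. For a map $u$ from a closed Riemann surface $(\Sigma,j)$ to $N$, put $E(u)=\frac12\int_\Sigma|du|^2$ and $\db u=\frac12(du+J\circ du\circ j)$. Then
\begin{equation}\label{defD}
D(u)=D(u,j):=\int_\Sigma|\db u|^2=E(u)-\int_\Sigma u^*\omega ,
\end{equation}
and the last term depends only on the homology class of $u$. When $u$ is weakly conformal, $E(u)$ is its area. One calls $u$ almost holomorphic if the deficit $D(u)$ is small.

We are concerned with the critical points of area and energy that have small deficit, and with the two gradient flows
\begin{equation}\label{flows}
\partial_tu=H\qquad\text{and}\qquad \partial_tu=\tau(u).
\end{equation}
The first is the mean curvature flow of immersed surfaces. The second is the harmonic map flow on a fixed Riemannian surface, where $\tau(u)=\operatorname{tr}\nabla du$ is the tension field. For a weakly conformal map we define $H$ by $\tau(u)=\frac12|du|^2H$, and $\|H\|$ is its $L^2$ norm for the induced area. We write $\|\tau(u)\|$ for the $L^2$ norm with respect to the fixed metric on $\Sigma$. When convenient, $N$ is isometrically embedded in a Euclidean space.

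The basic question is whether there is $\theta>0$ such that
\begin{equation}\label{Q}
D(u)^{1-\theta}\le\|H\|,\qquad\text{respectively}\qquad D(u)^{1-\theta}\le\|\tau(u)\|,
\end{equation}
whenever $D(u)$ is small. Simon's theorem \cite{Si} gives such inequalities if the metric is real analytic and $u$ is smoothly close to a fixed smooth critical point. A small deficit gives no such closeness: bubbles may form, the conformal structure may degenerate, and the nearby holomorphic curve may be singular or multiply covered. Moreover, for general smooth Riemannian targets the harmonic map flow can have several limits at infinite time \cite{T97}, and can be discontinuous at a finite singular time \cite{T04}.

For the energy, Topping \cite{T97} proved an inequality of type \eqref{Q} for maps from $S^2$ to $S^2$, and deduced that almost holomorphic flows have unique limits. Liu and Yang \cite{LY} extended his theorem to maps from $S^2$ into K\"ahler manifolds of nonnegative bisectional curvature. Under the same curvature condition, Song and Waldron \cite{SW} proved continuity at finite singular times, and He, Li and Song \cite{HLS} have recently refined their result. Other \L ojasiewicz inequalities with bubbling are known for maps between round two-spheres \cite{T04b,W23} and near trees with a single bubble \cite{MRS,R,RW,RWW}; see also \cite{LEF} on the energy levels near a two-sphere bubble tree.

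For the area, convergence of the mean curvature flow to a smooth limit is known under stability, curvature or closeness hypotheses \cite{Wa,TW,LS,KT}. However, singularities can form at infinite time \cite{STW,LT}, and even in a K3 surface an area minimizer need not consist of holomorphic curves \cite{MW}. As far as we know, both inequalities in \eqref{Q} have remained open for general K\"ahler manifolds, and the first one even for $\mathbb{CP}^2$.

Our purpose is to prove both, for every compact K\"ahler manifold with a smooth metric, under bounds on the energy and the topology of the domain. The idea is that the Cauchy--Riemann operator, together with the parameters that smooth the nodes of the limit curve, can be encoded in one holomorphic Fredholm map $F$ that does not involve the metric. Resolution of singularities provides a short vector $\dot\xi$ with $dF(\dot\xi)\approx F$. As this is a relation between vectors, every smoothly varying norm of $F$ grows at the same rate in the direction $\dot\xi$. Resolution is a known route to the classical \L ojasiewicz inequalities \cite{BM,Fe}, and finite-dimensional reductions near nodal curves are familiar from Gromov--Witten theory \cite{FO}.

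The solutions of the harmonic map flow that we consider are those of the following theorem of Struwe \cite{St}. For (iii) in this form, see \cite[Theorem 3.4 and Corollary 3.6]{SW}.

\begin{theorem}\label{struwe}
For $u_0\in H^1(\Sigma,N)$, the harmonic map flow has a global weak solution $u$ with nonincreasing energy and the following properties.
\begin{itemize}
\item[(i)] It is smooth on $\Sigma\times(0,\infty)$ away from finitely many points.
\item[(ii)] $\partial_tu\in L^2(\Sigma\times(0,\infty))$, and $u(t)\to u(T)$ in $H^1$ as $t\downarrow T$, for every $T\ge0$.
\item[(iii)] There is $\ve_*>0$ such that, if $R$ is small and $u(t)$ has energy at most $\ve\le\ve_*$ on $B_R(x)$ for $T-R^2\le t\le T$, then $R^l|\nabla^lu|(x,T)\le C_l\sqrt\ve$ for all $l\ge1$.
\end{itemize}
\end{theorem}

Our main results show that the convergence and continuity of almost holomorphic solutions require no curvature condition, and that the area has the same rigidity. The constants come from compactness and are not effective. We do not know whether the bound on the topology can be dropped, and we make no claim about smooth long-time existence of the mean curvature flow. The integrability of $J$ cannot be dropped (Remark \ref{AK}).

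Section 2 treats the area. It contains the first main result, Theorem \ref{area}, and its consequences for minimal surfaces and the mean curvature flow, Corollary \ref{mcf}. Section 3 treats the energy. It contains the second main result, Theorem \ref{energy}, and its consequences for the harmonic map flow, Corollary \ref{hmf}.

\section{\L ojasiewicz inequality for the area}

Surfaces in this section need not be connected, and $b(\Sigma)$ denotes the sum of the Betti numbers of $\Sigma$. An immersion of an oriented surface is regarded as a conformal map for the induced complex structure. When we deal with a sequence, constants are independent of its index $k$, and we often omit that index.

\begin{theorem}\label{area}
Let $N$ be a compact K\"ahler manifold and let $\Lambda>0$. There exist $\ve>0$ and $\theta\in(0,\frac12)$ with the following property. If $\Sigma$ is a closed Riemann surface and $u:\Sigma\to N$ is a smooth weakly conformal map with
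\[
b(\Sigma)\le\Lambda,\qquad \operatorname{Area}(u)\le\Lambda,\qquad D(u)<\ve,
\]
then
\begin{equation}\label{LA}
\Big(\operatorname{Area}(u)-\int_\Sigma u^*\omega\Big)^{1-\theta}\le\|H\|.
\end{equation}
\end{theorem}

The proof rests on four lemmas. The first provides the direction $\dot\xi$ mentioned in the introduction.

\begin{lemma}\label{euler}
Let $B$ and $B'$ be complex Banach spaces. Let $F$ be a holomorphic map from a neighbourhood of $0$ in $B\times\C^d$ to $B'$, such that $F(0)=0$ and $P=dF(0)|_B$ is Fredholm. Suppose that $\xi_k=(f_k,x_k)\to0$, that $0<\eta_k\to0$, and that
\[
\|F(\xi_k)\|\le C\eta_k\log(1/\eta_k).
\]
Then there are $\kappa>0$ and, along a subsequence, vectors $\dot\xi_k=(\dot f_k,\dot x_k)$ such that
\begin{equation}\label{eul}
\|\dot\xi_k\|\le\eta_k^\kappa,\qquad
\|dF(\xi_k)\dot\xi_k-F(\xi_k)\|\le\eta_k^{1+\kappa},
\end{equation}
and $|\dot x_k^i|\le C|x_k^i|$ for $1\le i\le d$.
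\end{lemma}

\begin{proof}
Write $B=\ker P\oplus B_1$ and $B'=\operatorname{im}P\oplus O$, with $\dim O<\infty$. Let $y$ consist of $x$ and the $\ker P$ component of $f$, and let $r$ be the $\operatorname{im}P$ component of $F(f,x)$. By the inverse function theorem, $(y,r)$ are holomorphic coordinates near $0$. In them,
\[
F=r+F_0(y)+A(y,r)r,
\]
where $F_0$ and $A$ are holomorphic with values in $O$ and $\mathcal L(\operatorname{im}P,O)$. The variable $y$ is finite-dimensional, and $\|r_k\|+|F_0(y_k)|\le C\eta\log(1/\eta)$. If we take $\dot r=r_k$, then
\begin{equation}\label{red}
dF(\xi_k)\dot\xi-F(\xi_k)=dF_0(y_k)\dot y-F_0(y_k)+O\big(\|r_k\|(|\dot y|+\|r_k\|)\big).
\end{equation}
It remains to choose $\dot y$.

Let $g_1,\dots,g_M$ be the functions $x^i$ together with those components of $F_0$ that do not vanish identically. By Hironaka's theorem \cite{Hi,BM}, there is a proper holomorphic map $\pi$ from a complex manifold onto a neighbourhood of $y=0$ such that $(g_1\cdots g_M)\circ\pi$ is locally a monomial times a unit. Lift the points $y_k$. Along a subsequence the lifts converge, and in suitable coordinates $v$ centred at their limit,
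\[
g_l\circ\pi=U_l\prod_i v_i^{a_{li}},\qquad U_l(0)\ne0 .
\]
Let $v_{i,k}$ be the coordinates of the lifts. We may assume that the limits
\[
w_i=\lim_{k\to\infty}\frac{\log|v_{i,k}|}{\log\eta_k}\in[0,\infty]
\]
exist. Put $V=\sum_i\min(w_i,2)\,v_i\,\partial/\partial v_i$ and $\dot y=d\pi(V)$, evaluated at the lift of $y_k$. Only indices with $w_i>0$ occur in $V$, so $|V|+|\dot y|\le\eta^c$ for some $c>0$. Moreover,
\begin{equation}\label{logder}
dg_l(y_k)\dot y=\Big(\sum_ia_{li}\min(w_i,2)+O(\eta^c)\Big)g_l(y_k).
\end{equation}
In particular $|\dot x^i|\le C|x^i|$.

Now let $g_l$ be a component of $F_0$. The limit of $\log|g_l(y_k)|/\log\eta_k$ is $p=\sum_ia_{li}w_i$, where $0\cdot\infty=0$. The bound on $F_0(y_k)$ gives $p\ge1$. If $p>1$, then both $g_l(y_k)$ and $dg_l(y_k)\dot y$ are $O(\eta^{1+c'})$ for some $c'>0$. If $p=1$, then $w_i\le1$ whenever $a_{li}\neq0$, so the bracket in \eqref{logder} equals $1+O(\eta^c)$. In either case $dg_l(y_k)\dot y-g_l(y_k)=O(\eta^{1+c'})$ with $c'>0$. Together with \eqref{red}, this proves \eqref{eul} for small $\kappa$.
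\end{proof}

Next we fix notation for degenerating surfaces. Let $S$ be a closed Riemann surface with $m\ge0$ pairs of mutually disjoint coordinate discs $\{|\zeta_\nu^\pm|\le4\}$. Their centres are called nodes. Let $\mu_\sigma$ be smooth Beltrami differentials on $S$ that vanish on these discs and depend holomorphically on $\sigma$ near $0\in\C^l$, with $\mu_0=0$.

For small $\lambda\in(\C^*)^m$, give $S$ the complex structure defined by $\mu_\sigma$, delete the discs $|\zeta_\nu^\pm|<|\lambda_\nu|/4$, and glue by $\zeta_\nu^+\zeta_\nu^-=\lambda_\nu$. The resulting surfaces $S_{\sigma,\lambda}$ form a \emph{plumbing family}. Each is the union of the fixed piece
\[
K=S\setminus\bigcup_{\nu,\pm}\{|\zeta_\nu^\pm|<1\}
\]
and the necks $A_\nu=\{|\lambda_\nu|\le|\zeta_\nu^+|\le1\}$. In the coordinate $w=x+iy=-\log\zeta^+_\nu$, the neck is the flat cylinder $[0,L_\nu]\times S^1$, where $L_\nu=-\log|\lambda_\nu|$. We divide it into the pieces $Q_{\nu,i}=A_\nu\cap\{i\le x\le i+1\}$.

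We call a sequence of smooth maps $u_k:S_{\sigma_k,\lambda_k}\to N$ \emph{regular} if $(\sigma_k,\lambda_k)\to0$, the numbers $\eta_k=D(u_k)^{1/2}$ are positive and tend to zero, and the following conditions hold.
\begin{itemize}
\item[(R1)] Away from the nodes, $u_k$ converges in $W^{1,4}_{\rm loc}$ to a holomorphic map $u_\infty:S\to N$ that takes equal values at paired nodes.
\item[(R2)] For each $\nu$ there is a holomorphic coordinate ball in $N$ whose concentric half contains $u_k(\{|\lambda_\nu|/4\le|\zeta_\nu^+|\le4\})$ for all $k$.
\item[(R3)] $\|\db u_k\|_{L^4(K)}+\sum_{\nu,i}\|\db u_k\|_{L^4(Q_{\nu,i})}\le C\eta_k\log(1/\eta_k)$.
\end{itemize}

The second lemma is the main step.

\begin{lemma}\label{deform}
Let $u_k$ be a regular sequence. There is $\kappa'>0$ such that, along a subsequence, the map $u_k$ and the complex structure of its domain admit $C^1$ deformations $(u_s,j_s)$, with $u_s\in W^{1,4}$, for which $Z=\partial_su_s|_{s=0}$ satisfies
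\begin{equation}\label{gain}
\|Z\|_{L^\infty}\le\eta_k^{\kappa'},\qquad
\frac{d}{ds}\Big|_{s=0}D(u_s,j_s)=(2+o(1))\,\eta_k^2 .
\end{equation}
\end{lemma}

\begin{proof}
On the discs and the neck belonging to a pair of nodes, we always use the chart of (R2), and we omit $\nu$. Fix a radial cutoff $\chi$ with $\chi(\zeta)=1$ for $|\zeta|\le2$ and $\chi(\zeta)=0$ for $|\zeta|\ge3$.

\emph{Step 1: the map $F$.} Take holomorphic charts $\phi_i$ of $N$ and a partition of unity $\rho_i$ on $S$ such that $u_\infty(\operatorname{supp}\rho_i)$ lies in the domain of $\phi_i$. On each pair of discs we use only the chart of (R2). The formula
\[
\Phi_z^{-1}(q)=\sum_i\rho_i(z)\,(d\phi_i)_{u_\infty(z)}^{-1}\big(\phi_i(q)-\phi_i(u_\infty(z))\big)
\]
defines biholomorphisms $\Phi_z$ from a small ball in $T_{u_\infty(z)}N$ onto a neighbourhood of $u_\infty(z)$. They depend smoothly on $z\in S$, and on the discs $\Phi_z(v)=u_\infty(z)+v$.

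Let $B$ be the space of sections $f\in W^{1,4}(S,u_\infty^*TN)$ that are holomorphic on the discs $|\zeta^\pm|<1$ and take equal values at paired nodes. Let $B'$ be the space of $L^4$ forms of type $(0,1)$ on $K$ with values in $u_\infty^*TN$. For small $f\in B$, write $a^\pm=u_\infty+f$ on a pair of discs and $a_0=a^\pm(0)$. On $K$ set
\[
\hat f=f+\sum_{\nu,\pm}\chi(\zeta^\pm)\big(a^\mp(\lambda/\zeta^\pm)-a_0\big).
\]
For $\xi=(f,\sigma,\lambda)$, define a $W^{1,4}$ map $G_\xi:S_{\sigma,\lambda}\to N$ by
\[
G_\xi(z)=\Phi_z(\hat f(z))\ \text{ on }K,\qquad
G_\xi=a^+(\zeta^+)+a^-(\zeta^-)-a_0\ \text{ on }A .
\]
It is holomorphic on the necks. On $K$ put
\[
F(\xi)=(d\Phi_z)^{-1}\big(\partial_{\bar z}G_\xi-\mu_\sigma\,\partial_zG_\xi\big)\,d\bar z\in B'.
\]
This expression makes sense also when some $\lambda_\nu$ vanish. In a local trivialization its coefficient is
\[
\hat f_{\bar z}+p(z,\hat f)-\mu_\sigma\big(\hat f_z+q(z,\hat f)\big),
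\]
where $p$ and $q$ are smooth, and holomorphic in their second argument. By Cauchy's formula, $\hat f$ depends holomorphically on $(f,\lambda)$. Since $W^{1,4}\subset C^0$, the map $F$ is holomorphic near $0$. Also $F(0)=0$.

When $\lambda=0$ we have $\hat f=f$. Hence $dF(0)|_B$ is the restriction of a linear Cauchy--Riemann operator $\mathcal P:W^{1,4}\to L^4$ on the closed surface $S$, equal to $\db$ on the discs. Extending forms by zero, we see that $B$ has finite codimension in $\mathcal P^{-1}(B')$. As $\mathcal P$ is Fredholm, so is $dF(0)|_B$.

\emph{Step 2: placing $u=u_k$ in this family.} On the infinite cylinder containing $A$, define
\[
e^0(w)=\frac1{2\pi}\int_A\coth\Big(\frac{w-w'}2\Big)u_{\bar w}(w')\,dx'dy',\qquad
e=\chi(\zeta^+)\chi(\zeta^-)e^0 .
\]
Then $e_{\bar w}=u_{\bar w}$ on $A$. The kernel is bounded away from its pole. So (R3) and the local elliptic estimate give
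\begin{equation}\label{ebound}
\|e\|_{L^\infty}+\sup_x\|e\|_{W^{1,4}([x,x+1]\times S^1)}\le C\eta\log(1/\eta).
\end{equation}
Since $e^0$ tends exponentially to constants at both ends, integration by parts gives $\|e^0_w\|_{L^2}=\|e^0_{\bar w}\|_{L^2}$. Thus, with no logarithm,
\begin{equation}\label{beur}
\|e_w\|_{L^2(A)}\le C\eta .
\end{equation}
We do this for each neck and extend $e$ by zero.

The map $u-e$ is holomorphic on $A$. Its Laurent series has the form $a^+(\zeta^+)+a^-(\zeta^-)-a_0$ with $a^\pm(0)=a_0$. The coefficients are uniformly bounded, so
\begin{equation}\label{cauchy}
|(a^\pm)'|\le C\quad\text{on }|\zeta^\pm|\le\tfrac12 .
\end{equation}
Extend $a^\pm$ to $|\zeta^\pm|\le4$ by the formula
\[
a^\pm=u-e-\chi(\zeta^\pm)\big(a^\mp(\lambda/\zeta^\pm)-a_0\big),
\]
which already holds for $\frac14\le|\zeta^\pm|\le1$. Put $f_k=a^\pm-u_\infty$ on the discs and $f_k(z)=\Phi_z^{-1}(u(z))$ elsewhere. Then $f_k\in B$, and $\xi_k=(f_k,\sigma_k,\lambda_k)$ satisfies
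\[
u=G_{\xi_k}+e .
\]
By (R1), \eqref{ebound} and \eqref{cauchy}, $f_k\to0$ in $W^{1,4}$ outside the discs $|\zeta^\pm|<\frac14$. By Cauchy's formula the same holds inside them. Hence $\xi_k\to0$. By (R3) and \eqref{ebound}, $\|F(\xi_k)\|\le C\eta\log(1/\eta)$.

\emph{Step 3: the deformation.} Lemma \ref{euler}, with $x=(\sigma,\lambda)$, provides $\dot\xi=(\dot f,\dot\sigma,\dot\lambda)$. For each neck, $\beta=\dot\lambda/\lambda$ is bounded, and so
\begin{equation}\label{beta}
|\beta|\,|\lambda|^{1/3}=|\beta|^{2/3}|\dot\lambda|^{1/3}\le C\eta^{\kappa/3}.
\end{equation}
Write $\xi_s=\xi_k+s\dot\xi=(f_s,\sigma_s,\lambda_s)$. Choose a smooth function $\gamma:[0,L]\to[0,1]$ that equals $0$ on the first third and $1$ on the last third, with $|\gamma'|\le C/L$. Define diffeomorphisms $\varphi_s:S_{\sigma,\lambda}\to S_{\sigma_s,\lambda_s}$ as the identity on $K$, and on $A$ by
\begin{equation}\label{stretch}
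\zeta^+\circ\varphi_s=(1+s\beta)^{\gamma(x)}\zeta^+,\qquad
\zeta^-\circ\varphi_s=(1+s\beta)^{1-\gamma(x)}\zeta^- .
\end{equation}
Let $j_s$ be the complex structure pulled back by $\varphi_s$, and set
\[
u_s=G_{\xi_s}\circ\varphi_s+(1+s)e .
\]
On $K$ we have $|Z|\le C\|\dot\xi\|+C|e|$. On $A$,
\begin{align*}
Z={}&\dot f(\zeta^+)+\dot f(\zeta^-)-\dot f(0)+e\\
&+\beta\gamma\,\zeta^+(a^+)'(\zeta^+)+\beta(1-\gamma)\,\zeta^-(a^-)'(\zeta^-).
\end{align*}
Here $|\zeta^+|\le|\lambda|^{1/3}$ wherever $\gamma\ne0$, and $|\zeta^-|\le|\lambda|^{1/3}$ wherever $\gamma\neq1$. The first estimate in \eqref{gain} now follows from \eqref{eul}, \eqref{ebound}, \eqref{cauchy} and \eqref{beta}.

\emph{Step 4: the derivative of $D$.} For a complex structure with Beltrami coefficient $\mu$ in a coordinate $z$, the density of $D$ is
\[
\frac{2\,|u_{\bar z}-\mu u_z|_g^2}{1-|\mu|^2}.
\]
On $K$, the density of $D(u_s,j_s)$ is therefore a Hermitian form evaluated on
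\[
W_s=F(\xi_s)+(1+s)\,e_{\bar z}\,d\bar z .
\]
The coefficients of this form are smooth functions of $z$, $u_s(z)$ and $\sigma_s$. Their $s$-derivatives at $0$ are $O(|Z|+|\dot\sigma|)=o(1)$. By \eqref{eul}, $\partial_sW_s|_{s=0}=W_0+O(\eta^{1+\kappa})$ in $L^4$, while $\|W_0\|_{L^2}\le C\eta$. So $K$ contributes $2\int_K|\db u|^2+o(\eta^2)$ to the derivative.

On $A$, the Beltrami coefficient $\mu'_s$ of $j_s$ in the coordinate $w$ vanishes at $s=0$, and its derivative there is $-\beta\gamma'/2=O(1/L)$. Since $G_{\xi_s}\circ\varphi_s$ is $j_s$-holomorphic,
\[
(u_s)_{\bar w}-\mu'_s(u_s)_w=(1+s)(u_{\bar w}-\mu'_se_w).
\]
By \eqref{beur}, the neck contributes
\[
2\int_A|\db u|^2+O(\eta^2/L)+O(\eta^2\|Z\|_{L^\infty}).
\]
As $L\to\infty$, adding the contributions proves \eqref{gain}.
\end{proof}

To produce regular sequences we need two local estimates. They are versions of those in \cite{SU,QT,CL}, and we include the short proofs.

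\begin{lemma}\label{local}
There is $\ve_0>0$ such that the following holds for smooth maps into $N$ satisfying $|\tau(u)|\le h|\nabla u|+\tilde h$.

\noindent{\rm(i)} If $\|\nabla u\|_{L^2}+\|h\|_{L^2}+\|\tilde h\|_{L^2}\le2\ve_0$ on the flat disc $B_1$, then
\begin{align*}
\|\nabla u\|_{W^{1,3/2}(B_{1/2})}&\le C\big(\|\nabla u\|_{L^2}+\|\tilde h\|_{L^2}\big),\\
\|\db u\|_{L^4(B_{1/4})}&\le C\big(\|\db u\|_{L^2}+\|h\|_{L^2}+\|\tilde h\|_{L^2}\big).
\end{align*}

\noindent{\rm(ii)} Let $u$ have energy at most $\Lambda$ on $[0,L]\times S^1$. Put $Q_x=[x,x+1]\times S^1$ and $d(x)=\min(x,L-x)$. Suppose that, for all $x$,
\[
\|\nabla u\|_{L^2(Q_x)}+\|h\|_{L^2(Q_x)}\le\ve_0,\qquad \|\tilde h\|_{L^2(Q_x)}\le\ve_0e^{-d(x)},
\]
and
\begin{equation}\label{poh}
\Big|\int_{\{x\}\times S^1}\big(|u_x|^2-|u_y|^2\big)\,dy\Big|\le e^{-d(x)}.
\end{equation}
Then $\|\nabla u\|_{L^4(Q_x)}\le Ce^{-c\,d(x)}$ for $d(x)\ge3$, where $c,C>0$ depend only on $N$ and $\Lambda$.
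\end{lemma}

\begin{proof}
(i) We have $|\Delta u|\le(C|\nabla u|+h)|\nabla u|+\tilde h$. Let $\bar u$ be the mean of $u$ and $\chi$ a cutoff. Apply the $W^{2,3/2}$ estimate to $\chi(u-\bar u)$. By H\"older's inequality, the critical term is at most $C\ve_0\|\nabla(\chi(u-\bar u))\|_{L^6}$. It is absorbed, because $W^{1,3/2}\subset L^6$. This gives the first estimate.

In particular, $u(B_{1/2})$ lies in one chart of a fixed finite holomorphic atlas. As $N$ is K\"ahler, $\tau(u)=4(u_{z\bar z}+\Gamma(u)(u_z,u_{\bar z}))$ in this chart. Hence
\[
\|\partial_zu_{\bar z}\|_{L^{3/2}(B_{1/2})}\le C\big(\|h\|_{L^2}+\|u_{\bar z}\|_{L^2(B_{1/2})}\big)\|\nabla u\|_{L^6(B_{1/2})}+C\|\tilde h\|_{L^2}.
\]
The interior estimate for $\partial_z$ gives the second inequality.

(ii) Let $M(R)$ be the integral of $|\nabla u|^2$ over $\{d\ge R\}$, and let $\bar u(x)$ be the mean of $u$ on $\{x\}\times S^1$. Let $\chi(x)$ be the piecewise linear cutoff between $\{d\ge R+1\}$ and $\{d\le R\}$. Then
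\[
\int\chi|u_y|^2\le\int\chi\,\nabla u\cdot\nabla(u-\bar u)
=-\int\chi\,\Delta u\cdot(u-\bar u)-\int\chi'\,u_x\cdot(u-\bar u).
\]
By Poincar\'e's inequality, the last term is at most $C(M(R)-M(R+1))$. For the other term, let $Q_x^*$ be the concentric cylinder of length $3$. The equation and (i) give
\[
\|\Delta u\|_{L^1(Q_x)}\le C\ve_0\|\nabla u\|_{L^2(Q_x)}+Ce^{-d(x)},
\]
\[
\|u-\bar u\|_{L^\infty(Q_x)}\le C\|\nabla u\|_{L^2(Q^*_x)}+Ce^{-d(x)}.
\]
Summing over unit cylinders and using \eqref{poh}, we obtain
\[
M(R+1)\le C_1\ve_0M(R-1)+C_2\big(M(R)-M(R+1)\big)+Ce^{-R}.
\]
If $C_1\ve_0\le\frac12$, then $M(R+1)\le\frac{C_2+1/2}{C_2+1}M(R-1)+Ce^{-R}$. Thus $M$ decays exponentially, and (i) gives the $L^4$ bound.
\end{proof}

The last lemma is the usual bubbling construction \cite{Pa,FO,CL}, in the form that we need.

\begin{lemma}\label{compact}
Let $u_k:\Sigma_k\to N$ be smooth weakly conformal maps with $b(\Sigma_k)\le\Lambda$ and area at most $\Lambda$. Suppose that $0<\eta_k=D(u_k)^{1/2}\to0$ and $\|H_k\|\le\eta_k$. Then a subsequence is regular, after identifying the $\Sigma_k$ biholomorphically with members of a plumbing family.
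\end{lemma}

\begin{proof}
We use Deligne--Mumford compactness in the following form (see \cite[\S\S9--10]{FO} and \cite{HK}). Every sequence of stable marked Riemann surfaces of fixed type has a subsequence converging to a stable nodal curve. This subsequence can be written as $S_{\sigma_k,\lambda_k}$, with $(\sigma_k,\lambda_k)\to0$, for a plumbing family on the normalization $S$ of the limit. We mark three points on every component of $\Sigma_k$ and apply this result.

In any conformal coordinate, $|\tau(u_k)|=h|\nabla u_k|$, where $h=\frac12|H_k||\nabla u_k|$ and $\|h\|_{L^2}\le\eta_k$. Put $\ve_1=\ve_0^2/8$. By Lemma \ref{local}(i), a subsequence converges in $W^{1,4}_{\rm loc}$ away from the nodes and from finitely many points at which energy greater than $\ve_1$ concentrates. We now add marked points by two operations, passing to subsequences each time.
\begin{itemize}
\item If there is a concentration point, we take near it a disc of least radius that carries energy $\ve_1$. We mark its centre and one point of its boundary.
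\item If there is none, but a neck contains unit cylinders of energy at least $\ve_1$ whose distance to both ends tends to infinity, we mark a point on these cylinders.
\end{itemize}
Each operation keeps the old components of $S$ and creates at least one more. After the first, the limit map has energy at least $\ve_1$ on a new component, by Lemma \ref{local}(i). After the second, either the same is true or the first operation applies next. Since the energy is bounded, the process stops.

At that stage there are no concentration points. After shrinking the coordinate discs, every unit cylinder in a neck has energy at most $\ve_1$. By conformality the left side of \eqref{poh} vanishes, so Lemma \ref{local}(ii) applies. In particular, the oscillation of $u_k$ on the part $\{d\ge R\}$ of a neck is at most $Ce^{-cR}$. Hence the limit $u_\infty$ extends continuously to $S$, with equal values at paired nodes. It is holomorphic because $\eta_k\to0$. This proves (R1), and (R2) holds after shrinking the discs once more.

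Finally, Lemma \ref{local} gives $\|\db u_k\|_{L^4(K)}\le C\eta_k$ and
\[
\|\db u_k\|_{L^4(Q_{\nu,i})}\le C\min\big(\eta_k,e^{-c\,d(i)}\big).
\]
Summing over $i$ proves (R3).
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{area}]
If the theorem fails, then for every $k\ge3$ there is a weakly conformal map $u_k$ with topology and area bounded by $\Lambda$, such that
\[
0<\eta_k^2=D(u_k)<1/k,\qquad \|H_k\|<\eta_k^{2-2/k}\le\eta_k .
\]
By Lemma \ref{compact} we may assume that the sequence is regular. Take the deformation of Lemma \ref{deform}. The derivative of the energy with respect to the complex structure is a pairing with the Hopf differential, which vanishes because $u_k$ is weakly conformal. By \eqref{defD} and \eqref{gain}, with $dA$ the induced area element,
\[
(2+o(1))\eta_k^2=-\int\langle H_k,Z\rangle\,dA\le\sqrt\Lambda\;\eta_k^{2-2/k+\kappa'} .
\]
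This is impossible for large $k$.
\end{proof}

A holomorphic cycle is a finite sum of compact complex curves with positive integer multiplicities. The argument of \L ojasiewicz and Simon \cite{Si} gives the following consequences. Part (ii) covers smooth global solutions of the mean curvature flow, and also allows singular times.

\begin{corollary}\label{mcf}
Let $\Lambda$, $\ve$ and $\theta$ be as in Theorem \ref{area}.

\noindent{\rm(i)} Let $u:\Sigma\to N$ be a closed oriented branched minimal surface with $b(\Sigma)\le\Lambda$ and area at most $\Lambda$. Then either $u$ is holomorphic, or $\operatorname{Area}(u)\ge\int_\Sigma u^*\omega+\ve$.

\noindent{\rm(ii)} Let $(m_t)_{t\ge0}$ be an integral Brakke flow in $N$. Suppose that, for almost every $t$, $m_t$ is the area measure of a closed oriented immersed surface $\Sigma_t$ in a fixed homology class $\alpha$, with $b(\Sigma_t)\le\Lambda$. If $m_0(N)\le\Lambda$ and $m_0(N)<\omega(\alpha)+\ve$, then $m_t$ converges, as $t\to\infty$, to the area measure of a holomorphic cycle $T_\infty$, and
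\[
0\le m_t(N)-\omega(\alpha)\le Ct^{-1/(1-2\theta)} .
\]
If the flow is smooth, the flat distance from $\Sigma_t$ to $T_\infty$ is at most $Ct^{-\theta/(1-2\theta)}$.
\end{corollary}

\begin{proof}
Part (i) is \eqref{LA} with $H=0$.

For (ii), note that the mean curvature of an immersion agrees almost everywhere with that of its varifold. Indeed, two smooth sheets have the same second fundamental form almost everywhere on their intersection. The function $D(t)=m_t(N)-\omega(\alpha)$ is nonnegative and nonincreasing, and $D'\le-\|H\|^2$ almost everywhere. Where $D>0$, \eqref{LA} gives
\[
(D^{2\theta-1})'\ge1-2\theta,\qquad -(D^\theta)'\ge\theta\|H\| .
\]
Once $D$ vanishes, so does $H$. Therefore
\begin{equation}\label{length}
D(t)\le Ct^{-1/(1-2\theta)},\qquad \int_t^\infty\|H\|\,dt'\le\theta^{-1}D(t)^\theta .
\end{equation}

For smooth $\phi\ge0$, Brakke's inequality shows that
\[
m_t(\phi)+\sqrt\Lambda\,\|\nabla\phi\|_{L^\infty}\int_t^\infty\|H\|\,dt'
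\]
is nonincreasing. So $m_t$ converges to a measure $m_\infty$ of mass $\omega(\alpha)$. Along some sequence of times, the currents $\Sigma_t$ converge to an integral cycle $T_\infty$ with $|T_\infty|\le m_\infty$ and $T_\infty(\omega)=\omega(\alpha)$. By Wirtinger's inequality, $|T_\infty|=m_\infty$ and $T_\infty$ is calibrated by $\omega$. By King's theorem \cite{Ki}, an integral cycle calibrated by $\omega$ is a holomorphic cycle.

For a smooth flow, the chain swept out after time $t$ has mass at most $\sqrt\Lambda\int_t^\infty\|H\|\,dt'$. With \eqref{length}, this gives the last assertion.
\end{proof}

\section{\L ojasiewicz inequality for the Dirichlet energy}

In this section $\Sigma$ is a fixed closed, connected, oriented Riemannian surface, and maps are no longer assumed conformal.

\begin{theorem}\label{energy}
Let $N$ be a compact K\"ahler manifold and let $\Lambda>0$. There exist $\ve>0$ and $\theta\in(0,\frac12)$, depending on $\Sigma$, $N$ and $\Lambda$, such that every smooth map $u:\Sigma\to N$ with $E(u)\le\Lambda$ and $D(u)<\ve$ satisfies
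\begin{equation}\label{LE}
D(u)^{1-\theta}\le\|\tau(u)\| .
\end{equation}
In particular, such a map is holomorphic if it is harmonic.
\end{theorem}

\begin{proof}
Otherwise there are maps $u_k$ with $E(u_k)\le\Lambda$ and
\[
0<\eta_k^2=D(u_k)<1/k,\qquad\|\tau(u_k)\|<\eta_k^{2-2/k}\le\eta_k .
\]
We apply Lemma \ref{deform} to a plumbing family whose members are all biholomorphic to $\Sigma$.

Lemma \ref{local}(i) applies with $h=0$ and $\tilde h=|\tau(u_k)|$, since magnifying a disc decreases the $L^2$ norm of the tension. So we can run the marking process of Lemma \ref{compact}, starting from three fixed points. As the complex structure is fixed, the outcome is the usual bubble tree \cite{Pa}. Its root is $\Sigma$. Every other vertex $v$ is a sphere with coordinate $z_v=(z-c_v)/r_v$, where $z$ is a fixed local conformal coordinate on $\Sigma$, and $c_v,r_v$ depend on $k$. If $p$ is the parent of $v$, then
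\[
r_v/r_p\to0,\qquad (c_v-c_p)/r_p\to q_v\in\C .
\]
For the root we take $c_p=0$ and $r_p=1$. The point $z_v=\infty$ is attached to the point $z_p=q_v$, and different children are attached at different points.

Let $S$ be the disjoint union of these components. For a small fixed $\rho>0$, put
\[
\zeta_v^+=(z_p-q_v)/\rho,\qquad \zeta_v^-=1/(\rho z_v).
\]
Let $\vartheta_v$ be a cutoff that equals $1$ on $\{|\zeta_v^+|\le4\}$ and is supported in a slightly larger disc. Let $T_\sigma$ be the diffeomorphism of $S$ given by $z_p\mapsto z_p+\sigma_v\vartheta_v(z_p)$ on each of these discs, and by the identity elsewhere. Its Beltrami coefficient $\mu_\sigma$ is holomorphic in $\sigma$ and defines a plumbing family. Apply $T_\sigma$, and then the affine maps
\[
z_v\mapsto z_p=q_v+\sigma_v+\rho^2\lambda_vz_v
\]
successively down to the root. This defines a biholomorphism $\Psi_{\sigma,\lambda}:S_{\sigma,\lambda}\to\Sigma$. Choose $(\sigma_k,\lambda_k)\to0$ by
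\[
q_v+\sigma_v=(c_v-c_p)/r_p,\qquad\rho^2\lambda_v=r_v/r_p,
\]
and use $\Psi_{\sigma_k,\lambda_k}$ to regard $u_k$ as a map on $S_{\sigma_k,\lambda_k}$.

The circle $\{x\}\times S^1$ in a neck bounds a coordinate disc in $\Sigma$ of radius at most $Ce^{-x}$. Hence $\|\tilde h\|_{L^2(Q_x)}\le Ce^{-x}\eta_k$. Pohozaev's identity on that disc bounds the left side of \eqref{poh} by $Ce^{-x}\eta_k\sqrt\Lambda$. So Lemma \ref{local}(ii) applies, and the sequence is regular, exactly as in Lemma \ref{compact}.

Take the deformation constructed in Lemma \ref{deform}. The diffeomorphisms
\[
\psi_s=\Psi_{\sigma_s,\lambda_s}\circ\varphi_s\circ\Psi_{\sigma,\lambda}^{-1}
\]
of $\Sigma$ satisfy $j_s=\psi_s^*j$. Let $Y=\partial_s\psi_s|_{s=0}$. On $K$, the map $\Psi_{\sigma,\lambda}$ depends smoothly on the parameters up to $\lambda=0$. Thus $|Y|\le C\|\dot\xi\|$ there. A point of the neck $A_v$ is sent to $z_p=q_v+\sigma_v+\rho\zeta^+$. By \eqref{stretch}, the $s$-derivative of this coordinate is $\dot\sigma_v+\rho\beta\gamma\zeta^+$. The remaining affine maps are polynomial in the parameters. Since $|\gamma\zeta^+|\le|\lambda|^{1/3}$, \eqref{beta} yields
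\[
\|Y\|_{L^\infty}\le C\eta_k^{\kappa/3}.
\]

We have $D(u_k,j_s)=D(u_k\circ\psi_s^{-1},j)$. Adding the variations of the map and of the complex structure, we obtain from \eqref{gain}
\[
(2+o(1))\eta_k^2=-\int_\Sigma\big\langle\tau(u_k),Z-du_k(Y)\big\rangle
\le C\eta_k^{2-2/k}\big(\eta_k^{\kappa'}+\eta_k^{\kappa/3}\big).
\]
This is a contradiction for large $k$.
\end{proof}

We now turn to the harmonic map flow. At finite singular times we follow the method of Waldron \cite{W25}, with the cutoff used in \cite{RWW}. Those papers work on $\mathbb R^2$, so we give the argument on $\Sigma$.

\begin{corollary}\label{hmf}
Let $N$ be a compact K\"ahler manifold and let $\Lambda>0$. There exist $\ve',a>0$ such that, if $E(u_0)\le\Lambda$ and $D(u_0)<\ve'$, the solution of Theorem \ref{struwe} has the following properties.

\noindent{\rm(i)} There are a holomorphic map $u_\infty:\Sigma\to N$ and a finite set $X\subset\Sigma$ such that, as $t\to\infty$, $u(t)\to u_\infty$ weakly in $H^1(\Sigma)$ and smoothly on compact subsets of $\Sigma\setminus X$. Moreover,
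\[
\|u(t)-u_\infty\|_{L^2}\le Ct^{-a},
\]
and the energy measure of $u(t)$ converges to that of $u_\infty$ plus point masses on $X$.

\noindent{\rm(ii)} At every finite singular time $T$, the map $u(T)$ extends continuously to $\Sigma$.
\end{corollary}

\begin{proof}
Let $\ve'$ be half the smaller of the constants in Theorem \ref{energy} for $(\Sigma,\Lambda)$ and for $(S^2,\Lambda+1)$. Let $\theta$ be the smaller of the two exponents. Between singular times, $\frac d{dt}D(u(t))=-\|\tau\|^2$. At a singular time $D$ cannot increase, by Fatou's lemma and Theorem \ref{struwe}(ii). Thus $D(u(t))<\ve'$ for all $t$.

(i) After the last singular time, \eqref{LE} gives the estimates \eqref{length} with $\partial_tu$ in place of $H$. So $u(t)$ converges in $L^2$ at the rate $a=\theta/(1-2\theta)$, and hence weakly in $H^1$. For smooth $\phi$,
\begin{equation}\label{locen}
\Big|\frac d{dt}\int\tfrac12\phi|du|^2\Big|\le\|\phi\|_{L^\infty}\|\partial_tu\|^2+\sqrt{2\Lambda}\,\|\nabla\phi\|_{L^\infty}\|\partial_tu\| .
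\end{equation}
The right side is integrable, so the energy measures converge. Let $X$ be the set of atoms of the limit with mass at least $\ve_*$. Theorem \ref{struwe}(iii) gives smooth convergence away from $X$. Since $D(u(t))\to0$, the limit is holomorphic there. It has finite energy, so its singularities are removable \cite{SU}.

(ii) Take a conformal coordinate $x\in B_1$ centred at a singular point, in which the metric is $\varrho|dx|^2$ with $\varrho(0)=1$. The Euclidean tension is $\tau_0=\varrho\,\partial_tu$. Let $\chi\in C_c^\infty(B_1)$ be a cutoff equal to $1$ on $B_{1/2}$. For $t$ close to $T$, put
\[
R=\sqrt{T-t},\qquad W=\chi^2e^{-|x|^2/4R^2},\qquad \hat\tau=\tau_0-\frac{x\cdot\nabla u}{2R^2},
\]
\[
\Theta=\frac12\int|\nabla u|^2W,\qquad \delta^2=R^2\int|\hat\tau|^2W+R .
\]
Terms containing $\nabla\chi$ carry a factor that is exponentially small in $1/R^2$. Pohozaev's identity with weight $W$ reads
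\begin{equation}\label{wpoh}
\int\langle\hat\tau,x\cdot\nabla u\rangle W=-\frac1{4R^2}\int|x|^2|\nabla u|^2W+O(R^4).
\end{equation}
By the Cauchy--Schwarz inequality it implies
\begin{equation}\label{wP}
R^{-2}\int|x|^2|\nabla u|^2W+R^2\int|\tau_0|^2W\le C\delta^2 .
\end{equation}

Differentiating $\Theta$ and using \eqref{wpoh}, we find
\[
\frac{d\Theta}{dt}=-\int\big\langle\hat\tau,\hat\tau+(1-\varrho)\partial_tu\big\rangle W+O\big(1+R^2\|\partial_tu\|^2\big).
\]
Note that $(1-\varrho)^2W\le CR^2$. Set $s=-\log(T-t)$ and, with $C'$ large,
\[
\tilde\Theta=\Theta+C'\int_t^T\big(R^2\|\partial_tu\|^2+R^{-1}\big)\,dt' .
\]
Then
\begin{equation}\label{mono}
\frac{d\tilde\Theta}{ds}\le-\frac12\delta^2,\qquad 0\le\tilde\Theta-\Theta\le CR\le C\delta^2 .
\end{equation}
So $\tilde\Theta$ decreases to a limit $\Theta_\infty$, and $\liminf_{s\to\infty}\delta=0$.

Consider a time at which $\delta$ is small, and let $v(y)=u(Ry,t)$. By \eqref{wP},
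\[
\|\nabla v\|_{L^2(B_4\setminus B_{1/2})}+\|\tau(v)\|_{L^2(B_4)}\le C\delta .
\]
The small-energy $W^{2,2}$ estimate \cite[Lemma 2.1]{DT} then gives $\|v-\bar v\|_{W^{2,2}(B_2\setminus B_1)}\le C\delta$, where $\bar v$ is the mean on this annulus. Cut off $v-\bar v$ on the annulus and project to $N$. We obtain a smooth map $\tilde v:S^2\to N$ that equals $v$ on $B_1$ and is constant outside $B_2$. Using \eqref{wP} again, we have
\[
\|\tau(\tilde v)\|\le C\delta,\qquad D(\tilde v)\le\ve'+C\delta^2,\qquad|E(\tilde v)-\Theta|\le C\delta^2 .
\]
Theorem \ref{energy} now gives $D(\tilde v)\le C\delta^{1/(1-\theta)}$.

Maps $S^2\to N$ of energy at most $\Lambda+1$ represent only finitely many real homology classes, because these classes form a bounded subset of a lattice. Thus $\int\tilde v^*\omega$ lies in a fixed finite set $\mathcal A$. By \eqref{defD},
\[
\operatorname{dist}(\tilde\Theta,\mathcal A)\le C\delta^{1/(1-\theta)} .
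\]
After enlarging $C$, this also holds when $\delta$ is not small. It follows that $\Theta_\infty\in\mathcal A$, and that $(\tilde\Theta-\Theta_\infty)^{1-\theta}\le C\delta$ for large $s$. By \eqref{mono}, $-\frac d{ds}(\tilde\Theta-\Theta_\infty)^\theta\ge c\,\delta$. Hence $\int^\infty\delta\,ds<\infty$.

Let $\bar v(s)$ denote, as above, the mean of $u(t)$ on $B_{2R}\setminus B_R$. By \eqref{wP},
\[
\Big|\frac{d\bar v}{ds}\Big|\le CR\,\Big\|\partial_tu-\frac{x\cdot\nabla u}{2R^2}\Big\|_{L^2(B_{2R})}\le C\delta .
\]
So $\bar v(s)$ converges to a point $q$. The mean of $u(T)$ on the same annulus differs from $\bar v(s)$ by at most $C(\int_t^T\|\partial_tu\|^2dt')^{1/2}$, which tends to zero.

Finally, apply \eqref{locen} on $[T-R^2,T]$, with a cutoff supported in $B_{4R}\setminus B_{R/4}$. Since $u(T)\in H^1$, the energy on $B_{3R}\setminus B_{R/2}$ tends to zero as $R\to0$, uniformly on this time interval. By Theorem \ref{struwe}(iii), the oscillation of $u(T)$ on $B_{2R}\setminus B_R$ tends to zero. Therefore $u(x,T)\to q$ as $x\to0$.
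\end{proof}

\begin{remark}\label{AK}
Theorems \ref{area} and \ref{energy} fail for smooth almost K\"ahler metrics. On $(\mathbb R/\mathbb Z)^4$, take $\omega=dx_1\wedge dx_2+dy_1\wedge dy_2$ and, for a smooth function $a(y_2)$,
\[
g=dx_1^2+(dx_2-a\,dy_2)^2+(dy_1+a\,dx_1)^2+dy_2^2 .
\]
In the displayed orthonormal coframe $\omega$ has the standard form, so $g$ is compatible with $\omega$. The map $x\mapsto(x,y)$ from the square torus has area $\sqrt{1+a^2}$, energy $1+a^2/2$ and symplectic area $1$. Translations in $x$ are isometries, so this map is harmonic, and its image is minimal, whenever $a'(y_2)=0$. If $a$ has nonzero critical values tending to zero, we obtain critical points of both functionals with arbitrarily small positive deficit.
\end{remark}

\end{document}
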